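\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CA}[1]{\Pi^1_{#1}\text{-}\mathrm{CA}_0}
\newcommand{\ACA}{\mathrm{ACA}_0}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\Num}{\mathrm{Num}}
\newcommand{\Not}{\mathrm{Not}}

\begin{document}

\title[Ordinal Analysis by Copying]{Ordinal Analysis by Copying:\\ From the $\mu$-Calculus to ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the proof-theoretic ordinals of the full arithmetic $\mu$-calculus, of $\Pi^1_k\text{-}\mathrm{CA}_0$ for every $k\geq 1$, and of ZFC. The notations are finite partial orders with some extra relations, reduced by means of two copying rules.

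All the upper bounds come from one collapsing theorem. In its proof, a negated formula is witnessed by a suspended finite refutation, and collapsing consists of copying that witness below a given point.
\end{abstract}

\maketitle

\section{Introduction}

This paper gives an exact ordinal analysis of the arithmetic $\mu$-calculus and then carries the argument up to $\ZFC$. Towsner \cite{T-half} treats the fragment of the $\mu$-calculus with one level of nesting. Using the notations of \cite{T-poly}, he bounds from above the heights of cut-free infinitary proofs of its positive theorems. The whole calculus has the strength of $\CA{2}$ \cite{Mollerfeld}. Other analyses at this level and beyond include Rathjen's for parameter-free $\Pi^1_2$-comprehension \cite{Rathjen} and Towsner's qualitative one for second-order arithmetic $\mathrm{Z}_2$ \cite{T-full}. Arai \cite{Arai} determines the ordinals of the theories $\Delta^1_{N+2}\text{-}\mathrm{CA}+\mathrm{BI}$, and hence those of $\mathrm{Z}_2$ and of $\ZFC$ without power set. We know of no analysis by computable notations which reaches the power set axiom; the bounds for ZF in \cite{Arai-ZF} are countable but not computable.

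We assign ordinals $o(P)$ to finite structures $P$ called patterns. The definition is purely combinatorial and occupies Section \ref{sec:notations}. For certain chains $C_{n,m}$ and $D_n$ we prove
\[|\CA{k}|=\sup_m o(C_{k+1,m})\quad(k\geq 1),\qquad\qquad |\ZFC|=\sup_n o(D_n).\]
The second equation presupposes that $\ZFC$ is $\Pi^1_1$-sound, which we show is equivalent to the well-foundedness of all the $D_n$. The case $k=2$ extends the main theorem of \cite{T-half} to arbitrary nesting, with an optimal bound (Theorem \ref{thm:mu}).

Our patterns, and the first of our two rules, are modeled on Carlson's patterns of resemblance \cite{Carlson1,Carlson2}. Carlson proposed that such patterns should reach $\mathrm{Z}_2$, and that patterns of embeddings should go further. Pure patterns of order $2$ are known to give the ordinal of $\CA{1}$ \cite{CW,Wilken}, which agrees with our case $k=1$. The same rule underlies the Bashicu matrices, whose well-foundedness Hunter proved using stable ordinals \cite{Hunter}. Our reduction relation is not identical to either system, and we make no claim about their order types.

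The argument has three steps. The first is a collapsing theorem. As in \cite{T-half}, a negative statement is represented by a syntactic object which waits for a positive input. Ours is finite, in the spirit of \cite{Buchholz}, so it can be moved by copying finitely many points. The second step applies this to $\CA{k}$ and gives a matching well-foundedness proof. The third adds one pair of indiscernible points, which turns out to be enough for the power set axiom.

The reduction relation yields primitive recursive well-orderings cofinal in each of the ordinals above. We do not, however, give an algorithm for comparing $o(P)$ and $o(Q)$ for arbitrary patterns, or a translation into collapsing functions.

\section{Ordinal Notations}\label{sec:notations}

\subsection{Patterns}

\begin{definition}
A \emph{pattern} is a finite set of \emph{points} with:
\begin{itemize}
\item transitive irreflexive relations ${<_0}\supseteq{<_1}\supseteq{<_2}\supseteq\cdots$, all but finitely many of them empty, and
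\item a relation $E$ such that $E(d,a,b,c)$ implies $d<_0a<_0b<_0c$.
\end{itemize}
We write $<$ for $<_0$. A subset is \emph{initial} if it is closed downwards under $<$. A \emph{homomorphism} is a map which preserves $E$ and each $<_i$; it need not preserve their negations.
\end{definition}

One may think of the points as ordinals, of $a<_ib$ as $L_a\prec_{\Sigma_i}L_b$, and of $E(d,a,b,c)$ as saying that $a$ and $b$ have the same type over $d$ in $L_c$.

\begin{definition}
There are two kinds of \emph{copying step}.
\begin{itemize}
\item \emph{Reflection at $(a,b,j)$}, where $a<_{j+1}b$. Define $f$ on $\{x\mid x<b\}$ by letting $f(x)=x$ if $x<a$, and letting $f(x)$ be a new point otherwise. Declare $f(x)<_ia$ whenever $x<_ib$ and $i\leq j$.
\item \emph{Shift at $(d,a,b,c)$}, where $E(d,a,b,c)$. Define $f$ on $\{x\mid x<c\}$ by letting $f(x)=x$ if $x<d$, letting $f(b)=a$, and letting $f(x)$ be a new point otherwise. Declare $f(x)<_ic$ whenever $x<_ic$.
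\end{itemize}
In both cases the new points are distinct. We add them to the pattern, together with the declared relations and those needed to make $f$ a homomorphism, and close each $<_i$ under transitivity.
\end{definition}

The result is again a pattern. Indeed, a path of added $<$-edges between old points, passing only through new points, is the image of a chain, possibly followed by an edge to $a$ (for reflection) or to $c$ (for shift). In each case its endpoints were already related by $<$. There is no cycle among the new points because $f$ is injective.

\begin{definition}
An \emph{expansion} of $P$ is the result of finitely many copying steps, possibly none. We write $P^-$ for $P$ with its $<$-maximal points removed. When $P$ is non-empty, its \emph{reducts} are the patterns $(P')^-$ where $P'$ is an expansion of $P$.

We call $P$ \emph{well-founded} if no infinite sequence of successive reducts begins with $P$. In that case
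\[o(P)=\sup\{o(Q)+1\mid Q\text{ is a reduct of }P\}.\]
\end{definition}

\begin{definition}
The pattern $C_{n,m}$ has points $c_0,\ldots,c_m$, with $c_i<_lc_j$ exactly when $i<j$ and $l\leq n$, and with $E$ empty. For $n\geq 3$, the pattern $D_n$ is $C_{n,n}$ together with $E(c_0,c_1,c_2,c_j)$ for $3\leq j\leq n$.
\end{definition}

For example, the reducts of $C_{1,1}$ are the non-empty finite linear orders with no other relations, so $o(C_{1,1})=\omega$.

\subsection{Ordinals of Theories}

Let $\lhd$ be a primitive recursive relation on $\mathbb{N}$. We write $\WF(\lhd)$ for the statement that every non-empty set has a $\lhd$-minimal element. We write $|r|$ for the rank of $r$ in $\lhd$, with $|r|=\infty$ outside the well-founded part. When $T$ is $\Pi^1_1$-sound, $|T|$ is the supremum of $|r|+1$ over all $r$ and $\lhd$ with $T\vdash\WF(\lhd)$.

The finite sequences of successive reducts beginning with $P$, annotated with the steps used, form a primitive recursive tree whose root has rank $o(P)$. So $o(P)<|T|$ whenever $T$ proves that $P$ is well-founded. The Kleene--Brouwer ordering of this tree is then a primitive recursive well-ordering with order type between $o(P)$ and $|T|$.

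\section{Refutations as Witnesses}

Fix a primitive recursive relation $\lhd$. We describe a theory which says, among other things, that $\lhd$ is ill-founded. We then show that it is consistent as soon as $\lhd$ has an element of large enough rank.

\subsection{Language}

\begin{definition}
The \emph{objects} over a pattern $P$ are freely generated from the natural numbers and the points of $P$ by forming finite tuples. A map on points acts on objects by substitution. We write $x\ll a$ if $a$ is a point and every point occurring in $x$ is $<_1a$.

The \emph{basic} relation symbols, each with its evident meaning for objects, are:
\begin{itemize}
\item $x=y$, and $y=\langle x_1,\ldots,x_l\rangle$ for each $l$,
\item $\Num(x)$, and a symbol for each primitive recursive relation on numbers,
\item $x\ll a$, $E(d,a,b,c)$, and $a<_ib$ for each $i\geq 1$.
\end{itemize}
\end{definition}

We write $\vec x\ll a$ when each entry of $\vec x$ is $\ll a$.

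\begin{definition}
The \emph{bounded quantifiers} are $\exists y\,(y\ll b\wedge\cdots)$, with $b$ a variable other than $y$, and $\exists y\,(\Num(y)\wedge\cdots)$. A formula is \emph{primitive} if it is built from atoms by $\wedge$ and bounded quantifiers. It is \emph{bounded} if $\neg$ is allowed as well.

Our language is the least one containing the basic symbols, symbols $G(x)$ and $x\in y$, and a symbol $\Not_\phi(a,\vec x)$ for each of its primitive formulas $\phi(\vec x)$. Here $\vec x$ is a non-empty list of variables which includes those free in $\phi$.

When $\Gamma$ is a finite set of atoms and $\phi$ is primitive, $\Gamma+\phi$ is obtained by adding to $\Gamma$ all atoms of $\phi$, including the quantifier bounds, with fresh variables in place of the bound ones.
\end{definition}

The atom $\Not_\phi(a,\vec x)$ should be read as ``$\phi(\vec x)$ is false, for a reason stored below $a$''.

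\subsection{Inference Rules}

A rule has the form $\Delta\Rightarrow\phi_1\vee\cdots\vee\phi_l$. Here the $\phi_i$ are primitive, and $\Delta$ is a finite set of atoms in which all their free variables occur. We write $\bot$ when $l=0$. A primitive formula on the left stands for its atoms, with the bound variables made free.

\begin{definition}
The theory $\mathsf{S}$ has the following rules, where $A$ ranges over atoms, $\phi$ over primitive formulas, and $k$ over positive integers.
\begin{description}
\item[Basic] Every rule in the basic symbols which is true of the objects over every pattern.
\item[Eq] $A(x)\Rightarrow x=x$, and $x=y,\,A(x)\Rightarrow A(y)$.
\item[Set] $x\in y,\,y\ll a\Rightarrow x\ll a$, and
\begin{gather*}
y=\langle\ulcorner\phi\urcorner,b,\vec p\,\rangle,\ x\in y\ \Rightarrow\ x\ll b\wedge\phi(x,\vec p\,),\\
y=\langle\ulcorner\phi\urcorner,b,\vec p\,\rangle,\ x\ll b,\ \phi(x,\vec p\,)\ \Rightarrow\ x\in y.
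\end{gather*}
The equation abbreviates the two atoms $z=\ulcorner\phi\urcorner$ and $y=\langle z,b,\vec p\,\rangle$.
\item[Ax] $\Not_\phi(a,\vec x),\,\phi(\vec x)\Rightarrow\bot$.
\item[Cut] $\vec x\ll a\Rightarrow\Not_\phi(a,\vec x)\vee\phi(\vec x)$.
\item[Ind] With $i,j$ ranging over numbers,
\begin{multline*}
\vec x\ll a,\ z=0,\ \Num(m),\ \Not_\phi(a,m,\vec x)\ \Rightarrow\\
\Not_\phi(a,z,\vec x)\vee\exists i,j\,\bigl(j=i+1\wedge\Not_\phi(a,j,\vec x)\wedge\phi(i,\vec x)\bigr).
\end{multline*}
\item[Refl] The rule
\begin{multline*}
a<_{k+1}c,\ \vec p\ll a,\ b<_kc,\ \vec q\ll c,\ \phi(\vec p,b,\vec q\,)\ \Rightarrow\\
\exists b',\vec q\,'\ll a\,\bigl(b'<_ka\wedge\phi(\vec p,b',\vec q\,')\bigr).
\end{multline*}
\item[Shift] The rule
\begin{multline*}
E(d,a_1,a_2,c),\ \vec p\ll d,\ b<_kc,\ \vec q\ll c,\ \phi(\vec p,a_2,b,\vec q\,)\ \Rightarrow\\
\exists b',\vec q\,'\ll c\,\bigl(b'<_kc\wedge\phi(\vec p,a_1,b',\vec q\,')\bigr).
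\end{multline*}
\item[Desc] $G(x)\Rightarrow\exists y\,(\Num(y)\wedge y\lhd x\wedge G(y))$.
\end{description}

An \emph{instance} of a rule is obtained by substituting variables for variables. For a finite set of atoms $\Gamma$, we write $\Gamma\vdash_h\bot$ if there is an instance $\Delta\Rightarrow\phi_1\vee\cdots\vee\phi_l$ with $\Delta\subseteq\Gamma$ and $\Gamma+\phi_i\vdash_{h-1}\bot$ for every $i$. When $h=0$ this requires $l=0$. We call $\Gamma$ \emph{refutable} if $\Gamma\vdash_h\bot$ for some $h$.
\end{definition}

These are the dynamical proofs of \cite{CLR}, and the next lemma is the usual completeness theorem for them.

\begin{lemma}\label{lem:complete}
If no finite subset of a set of atoms is refutable, then the set is satisfiable in a classical model of $\mathsf{S}$, with the rules read as universally quantified implications.
\end{lemma}
\begin{proof}
By compactness we may assume that the set is finite. If $\Gamma$ is not refutable and contains the left side of an instance, then some $\Gamma+\phi_i$ is not refutable. Repeat this, attending to each of the countably many instances infinitely often. The variables in the union, modulo $=$, form the required model.
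\end{proof}

\subsection{States}

We now interpret the remaining symbols over a pattern. A witness for $\Not_\phi$ is a refutation which could be run if we were handed a witness for $\phi$. It comes with a chain of points long enough to pay for its steps.

\begin{definition}\label{def:holds}
Let $P$ be a pattern and $\tau$ an ordinal. We define inductively which atoms \emph{hold in $(P,\tau)$} of given objects. A primitive formula holds if its bound variables can be given values so that all its atoms hold. A \emph{state} is a tuple $(\Gamma,e,v_0,\ldots,v_h)$ where:
\begin{itemize}
\item $v_0<_1\cdots<_1v_h$ are points,
\item $\Gamma$ is a finite set of atoms, and $e$ assigns an object $e(z)\ll v_0$ to each variable $z$ of $\Gamma$,
\item every atom of $\Gamma$ holds under $e$.
\end{itemize}
The clauses of the induction are:
\begin{enumerate}
\item a basic atom holds if it is true,
\item $G(x)$ holds if $x$ is a number with $|x|\geq\tau$,
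\item $x\in y$ holds if $y=\langle\ulcorner\phi\urcorner,b,\vec p\,\rangle$, $x\ll b$, and $\phi(x,\vec p\,)$ holds,
\item $\Not_\phi(a,\vec p\,)$ holds if there are a state $(\Gamma,e,v_0,\ldots,v_h)$ with $v_h<a$ and variables $\vec z$ of $\Gamma$ such that $e(\vec z)=\vec p$ and $\Gamma+\phi(\vec z)\vdash_h\bot$.
\end{enumerate}
A state is \emph{refuted} if $\Gamma\vdash_h\bot$.
\end{definition}

The relation $\vdash_h$ was fixed beforehand, so all the clauses are positive.

\begin{lemma}\label{lem:persist}
Let $F\subseteq P$ be initial, let $f:F\to Q$ be a homomorphism, and let $\sigma\leq\tau$. If a primitive $\phi(\vec p\,)$ holds in $(P,\tau)$ and the points of $\vec p$ lie in $F$, then $\phi(f\vec p\,)$ holds in $(Q,\sigma)$. Hence $f$ takes states in $(P,\tau)$ with $v_h\in F$ to states in $(Q,\sigma)$.
\end{lemma}
\begin{proof}
Since $F$ is initial, it contains the points of all witnesses to bounded quantifiers. So it suffices to treat atoms, which we do by induction on Definition \ref{def:holds}. Homomorphisms preserve basic atoms, $G$ is preserved because $\sigma\leq\tau$, and (3) follows from the inductive hypothesis. In (4), every point of the state is below $a$, so is in $F$. By the inductive hypothesis, $(\Gamma,f\circ e,fv_0,\ldots,fv_h)$ is a state, and it witnesses $\Not_\phi(fa,f\vec p\,)$.
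\end{proof}

In particular, whatever holds in $P$ continues to hold in its expansions.

\begin{lemma}\label{lem:extend}
If $(\Gamma,e,\vec v)$ is a state and a primitive formula $\phi$ holds under $e$, then $e$ has an extension $e'$ such that $(\Gamma+\phi,e',\vec v)$ is a state.
\end{lemma}
\begin{proof}
Each witness is either a number or $\ll b$ for some $b$ already known to be $\ll v_0$. In both cases it is $\ll v_0$.
\end{proof}

\subsection{Collapsing}

\begin{lemma}\label{lem:store}
Let $(\Gamma,e,v_0,\ldots,v_h)$ be a state in $(P,\tau)$ with $h>0$. Let $a,\vec z$ be variables of $\Gamma$ with $e(\vec z)\ll e(a)$, and suppose $\Gamma+\phi(\vec z)\vdash_{h-1}\bot$. Then $\Not_\phi(a,\vec z)$ holds under $e$ in $(P',\tau)$ for some expansion $P'$ of $P$.
\end{lemma}
\begin{proof}
We have $e(a)<_1v_0<_1v_h$, so we may reflect at $(e(a),v_h,0)$. Let $f$ be the copying map. By Lemma \ref{lem:persist}, $(\Gamma,f\circ e,fv_0,\ldots,fv_{h-1})$ is a state, and $fv_{h-1}<e(a)$. The points of $e(\vec z)$ are below $e(a)$, so $f$ fixes them. Clause (4) now applies.
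\end{proof}

\begin{theorem}\label{thm:collapse}
If $P$ is well-founded then there is no refuted state in $(P,o(P))$.
\end{theorem}
\begin{proof}
Take a counterexample $(\Gamma,e,v_0,\ldots,v_h)$ with $\tau=o(P)$ least. We consider the first rule $\Delta\Rightarrow\phi_1\vee\cdots\vee\phi_l$ of the refutation, and identify variables with their values under $e$.

Suppose the rule is Desc, and let $Q=P^-$. By Lemma \ref{lem:persist}, $(\Gamma,e,v_0,\ldots,v_{h-1})$ is a state in $(Q,o(Q))$. Since $|x|\geq\tau>o(Q)$, there is a $y\lhd x$ with $|y|\geq o(Q)$, so $\phi_1$ holds in $(Q,o(Q))$. Lemma \ref{lem:extend} gives a refuted state there, contradicting the choice of $\tau$.

For the other rules, it suffices to find an expansion $P'$ and a refuted state in $(P',\tau)$ whose top point is below $v_h$. Such a state lies in the initial subset $Q=(P')^-$. By Lemma \ref{lem:persist} it is a refuted state in $(Q,o(Q))$, which is the same contradiction.

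Suppose the rule is Ax, so that both $\Not_\phi(a,\vec x)$ and $\phi(\vec x)$ hold. The former is witnessed by a state $(\Gamma',e',v'_0,\ldots,v'_{h'})$ with $v'_{h'}<a<v_h$, $e'(\vec z)=\vec x$, and $\Gamma'+\phi(\vec z)\vdash_{h'}\bot$. The latter says that $\phi(\vec z)$ holds under $e'$. Lemma \ref{lem:extend} gives a refuted state with top point $v'_{h'}$.

For each remaining rule we show that some $\phi_i$ holds in an expansion. Then $h>0$, and Lemma \ref{lem:extend} gives a refuted state $(\Gamma+\phi_i,e',v_0,\ldots,v_{h-1})$.
\begin{itemize}
\item For Basic, Eq, and Set, some $\phi_i$ already holds in $P$, by Definition \ref{def:holds}.
\item For Refl, reflect at $(a,c,k)$. For Shift, shift at $(d,a_1,a_2,c)$. In both cases the copying map $f$ fixes $\vec p$, and by Lemma \ref{lem:persist} we may take $b'=fb$ and $\vec q\,'=f\vec q$. (In Refl, $f\vec q\ll a$ because $k\geq 1$.)
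\item For Cut, the right branch gives $\Gamma+\phi(\vec x)\vdash_{h-1}\bot$. By Lemma \ref{lem:store}, the left disjunct holds in an expansion.
\item For Ind, we show by downward induction on $s\leq m$ that $\Not_\phi(a,s,\vec x)$ holds in an expansion. For $s=m$ this is a premise. Suppose it holds for $s+1$. Let $\Gamma'$ be $\Gamma$ together with $\Num(i)$, $\Num(j)$, $j=i+1$, and $\Not_\phi(a,j,\vec x)$. Assigning $s$ and $s+1$ to the fresh variables $i$ and $j$ gives a state for $\Gamma'$ with the chain $v_0,\ldots,v_h$. The right branch gives $\Gamma'+\phi(i,\vec x)\vdash_{h-1}\bot$, so Lemma \ref{lem:store} yields the claim for $s$. The case $s=0$ is the left disjunct.\qedhere
\end{itemize}
\end{proof}

\begin{definition}
For $1\leq n\leq\omega$, a \emph{tower of order $n$} is a classical model of $\mathsf{S}$ in which $G$ contains a number, together with elements $c_0,c_1,\ldots$ such that $c_i<_lc_j$ for all $i<j$ and all finite $l$ with $1\leq l\leq n$.
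\end{definition}

\begin{theorem}\label{thm:towers}
Let $r\in\mathbb{N}$.
\begin{enumerate}
\item Let $n\geq 1$. If every $C_{n,m}$ is well-founded with $o(C_{n,m})\leq|r|$, then there is a tower of order $n$.
\item If every $D_n$ is well-founded with $o(D_n)\leq|r|$, then there is a tower of order $\omega$ in which $E(c_0,c_1,c_2,c_j)$ holds for all $j\geq 3$.
\end{enumerate}
\end{theorem}
\begin{proof}
Consider the required atoms about the variables $c_i$, together with $\Num(x)$ and $G(x)$. Suppose $\Gamma\vdash_h\bot$ for a finite set $\Gamma$ of these. Let $P$ be $C_{n,m}$ with $m$ large in case (1), and $D_n$ with $n$ large in case (2). Send each variable $c_i$ to the point $c_i$ and $x$ to $r$, and take $h+1$ later points of $P$ as $v_0,\ldots,v_h$. This is a refuted state in $(P,o(P))$, contrary to Theorem \ref{thm:collapse}. So Lemma \ref{lem:complete} applies.
\end{proof}

\section{\texorpdfstring{$\CA{k}$ and the $\mu$-Calculus}{Comprehension and the mu-Calculus}}

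\subsection{Embedding}

Fix a tower of order $n$. Put $M_a=\{x\mid x\ll a\}$ and $M=\bigcup_jM_{c_j}$. For $k\geq1$, call $a$ \emph{$k$-correct} if $a<_kc_j$ for some $j$.

By Basic, $\ll$ and the $<_i$ are transitive, and $a<_1b$ implies $a\ll b$. When $a$ is $1$-correct, $M_a$ contains all numbers and is closed under tuples, and by Set it contains the members of its elements. In particular, bounded formulas are absolute between $M_a$, $M$, and the whole model. Basic also ensures that the numbers satisfy the successor axioms and the defining equations of all primitive recursive functions.

\begin{lemma}\label{lem:primitive}
For every bounded $\theta(\vec x)$ there is a primitive $\theta^+(\vec x,u_0,\ldots,u_\ell)$ which is equivalent to $\theta(\vec x)$ whenever $\vec x\ll u_0\ll\cdots\ll u_\ell$.
\end{lemma}
\begin{proof}
By induction on $\theta$. Atoms are left alone. The translation commutes with $\wedge$, after padding the lists $\vec u$ to the same length. It commutes with bounded quantifiers, since they range over elements $\ll u_0$. Finally, let $(\neg\theta)^+$ be $\Not_{\theta^+}(u_{\ell+1},\vec x,u_0,\ldots,u_\ell)$, and use Ax and Cut.
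\end{proof}

For any formula $\psi(\vec x)$, let $\psi^b$ be the result of restricting its unbounded quantifiers to elements $\ll b$. Let $\psi^\dagger(\vec x,b,\vec u)$ be the primitive formula
\[\vec x\ll b\ll u_0\ll\cdots\ll u_\ell\ \wedge\ (\psi^b)^+(\vec x,b,\vec u).\]
For $1$-correct $b$, this implies $M_b\vDash\psi(\vec x)$. Conversely, $M_{c_j}\vDash\psi(\vec x)$ implies $\psi^\dagger(\vec x,c_j,c_{j+1},\ldots,c_{j+\ell+1})$.

We define $\Sigma_k$ and $\Pi_k$ by counting unbounded quantifiers in front of a bounded matrix, and write $\prec_k$ for $\Sigma_k$-elementarity.

\begin{lemma}\label{lem:elementary}
If $k<n$ and $a$ is $(k+1)$-correct then $M_a\prec_kM$.
\end{lemma}
\begin{proof}
By induction on $k$, the case $k=0$ being absoluteness. Let $k\geq 1$. Suppose $M\vDash\psi(\vec p,z)$, where $\psi$ is $\Pi_{k-1}$ and $\vec p\in M_a$. It suffices to find such a $z$ in $M_a$.

Choose $j$ with $a<_{k+1}c_j$ and $z\ll c_j$. By the inductive hypothesis $M_{c_j}\vDash\psi(\vec p,z)$, so $\psi^\dagger(\vec p,z,c_j,\vec u)$ is true for $\vec u=c_{j+1},\ldots,c_{j+\ell+1}$. Apply Refl with $b=c_j$, $\vec q=(z,\vec u)$, and $c=c_{j+\ell+2}$. We obtain $z',b',\vec u\,'\ll a$ with $b'<_ka$ and $\psi^\dagger(\vec p,z',b',\vec u\,')$. Thus $b'$ is $k$-correct and $M_{b'}\vDash\psi(\vec p,z')$. By the inductive hypothesis, $M\vDash\psi(\vec p,z')$.
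\end{proof}

\begin{lemma}\label{lem:separation}
Let $k<n$, let $\theta(x,\vec p\,)$ be $\Sigma_k$ or $\Pi_k$, and let $b,\vec p\in M$. Then some $y\in M$ has as its members exactly those $x\ll b$ with $M\vDash\theta(x,\vec p\,)$. Moreover, $M$ satisfies induction on the numbers for $\theta$.
\end{lemma}
\begin{proof}
Choose $j$ with $b,\vec p\ll c_j$. By Lemma \ref{lem:elementary}, for $x\in M_{c_j}$ the formula $\theta(x,\vec p\,)$ is equivalent to $\theta^\dagger(x,\vec q\,)$, where $\vec q=\vec p,c_j,\ldots,c_{j+\ell+1}$. By Set we may take $y=\langle\ulcorner\theta^\dagger\urcorner,b,\vec q\,\rangle$. For $a=c_{j+\ell+2}$ and any number $i$, the atom $\Not_{\theta^\dagger}(a,i,\vec q\,)$ is equivalent to $\neg\theta(i,\vec p\,)$. So Ind gives induction.
\end{proof}

\begin{theorem}\label{thm:embed}
If there is a tower of order $k+1$ then $\CA{k}\nvdash\WF(\lhd)$.
\end{theorem}
\begin{proof}
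Take the numbers of $M$, with the sets $\{x\mid\Num(x)\wedge x\in y\}$ for $y\in M$. Number quantifiers are bounded, so $\Pi^1_k$ formulas become $\Pi_k$ formulas. By Lemma \ref{lem:separation}, this is a model of $\CA{k}$ in which the numbers in $G$ form a set. That set is non-empty, and by Desc it has no $\lhd$-minimal element.
\end{proof}

\subsection{Well-Foundedness}

We must show that $\CA{k}$ proves each $C_{k+1,m}$ well-founded. Reading $<_i$ as $\Sigma_i$-elementarity in $L$ would require too strong a theory. Instead we read $<_{i+1}$ as $\Sigma^1_i$-elementarity between $\omega$-models. Reflection along $<_1$ is then handled by nested consistency statements, as in \cite{Beklemishev}. The final appeal to the incompleteness theorem follows the method of \cite{PW}.

\begin{definition}
A pattern is a \emph{forest} if $E$ is empty, $<$ is linear, and:
\begin{itemize}
\item[(F1)] if $x<y<z$ and $x<_1z$ then $x<_1y$,
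\item[(F2)] if $x<y$, $x<_iz$, and $y<_iz$ then $x<_iy$.
\end{itemize}
\end{definition}

So $<_1$ is the ancestor relation of an ordered forest, and $<$ lists it in preorder. Each $C_{n,m}$ is a forest.

\begin{lemma}\label{lem:forest}
In a forest, reflection at $(a,b,j)$ inserts points $\tilde x=f(x)$, for $a\leq x<b$, immediately below $a$. Relations between old points do not change. For $i\geq 1$, the new relations are the images under $f$ of old ones, and $\tilde x<_iz$ where $i\leq j$, $x<_ib$, and $a\leq_iz$. Expansions and reducts of forests are forests.
\end{lemma}
\begin{proof}
If $y<a$, $y<_ib$, and $i\leq j$, then $y<_ia$ by (F2). It follows that the listed relations include all the declared ones and are already transitive.

For (F2), the $<_i$-predecessors of $\tilde x$ are the image of a $<_i$-chain. An old point $z$ gains $<_i$-predecessors only when $i\leq j$ and $a\leq_iz$. In that case its $<_i$-predecessors below $a$ are the images of those of $b$, and they are all $<_ia$.

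For (F1), we check that the points $\geq_1u$ form an interval. An old point $u$ is $<_1$ all the new points if $u<_1a$, and $<_1$ none of them otherwise. For $u=\tilde x$ we get the image of an interval, followed by the points $\geq_1a$ when $j\geq1$ and $x<_1b$. In the latter case the interval is all of $[x,b)$. Finally, removing the last point preserves both conditions.
\end{proof}

In the rest of this subsection, a \emph{model} is a countable coded $\omega$-model of $\ACA$ together with its satisfaction relation. It is a \emph{$\beta_i$-model} if it satisfies all true $\Sigma^1_i$ statements about its elements. This is a $\Pi^1_i$ condition, vacuous when $i=0$. For models, $W'\prec_iW$ means that $W'\in W$ and that $W$ satisfies ``$W'$ is a $\beta_i$-model''. Provably in $\ACA$, this relation is transitive, and it transfers $\Sigma^1_i$ statements about elements of $W'$ from $W$ to $W'$. We write $\vdash$ for provability in $\ACA$.

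\begin{definition}
Let $U(W)$ be the theory with a set constant $\mathbf{W}$ which consists of $\ACA$, ``$\mathbf{W}$ is a model'', and all statements $m\in\mathbf{W}$ and $m\notin\mathbf{W}$ true of $W$.

For a formula $\phi(W,\vec X)$, let $\Diamond_W\phi$ be the arithmetical formula saying that there are indices $\vec e$ with $\vec X=(W)_{\vec e}$ such that $U(W)+\phi(\mathbf{W},(\mathbf{W})_{\vec e})$ is consistent.

A statement is \emph{decided by $W$} if it has the form $W\vDash\chi(\vec X)$, or is an arithmetical statement about $\vec X$, where the $\vec X$ are elements of $W$.
\end{definition}

If such a statement is true then $U(W)$ proves it, and if it is false then $U(W)$ refutes it, since its truth value is recorded in the satisfaction relation. In particular, the choice of indices in $\Diamond_W\phi$ does not matter. Under the standing assumptions that $W$ is a model and that the other parameters belong to $W$, we may therefore use the following in $\ACA$.
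\begin{itemize}
\item[($\Diamond$1)] If $\phi\to\phi'$ is provable from the standing assumptions, so is $\Diamond_W\phi\to\Diamond_W\phi'$.
\item[($\Diamond$2)] If $\psi$ is decided by $W$, then $\psi\wedge\Diamond_W\phi\to\Diamond_W(\psi\wedge\phi)$ and $\Diamond_W\psi\to\psi$.
\item[($\Diamond$3)] If $W'\in W$ is a model, and each parameter of $\phi$ is $W'$ or an element of $W'$, then $\Diamond_W\phi\to\Diamond_{W'}\phi$.
\end{itemize}
The last holds because $U(W)$ proves every axiom of $U(W')$ when $W'$ is named by its index.

Given a forest, adjoin two points $s<_1t$ which are $<_1$ all the others. They take no part in copying steps. For $y\neq s$, let $y^{(i)}$ be its greatest $<_i$-predecessor, $y^{\leftarrow}$ its preceding sibling, and $y^{\downarrow}$ its last child, when these exist. Thus $y^{(1)}$ is the parent of $y$.

\begin{definition}
Take a set variable $W_y$ for each point $y$, and write $\Diamond_y$ for $\Diamond_{W_y}$. Let $R_y$ say that $W_y$ is a model and that $W_{y^{(i)}}\prec_{i-1}W_y$ for each $i\geq 1$ such that $y^{(i)}$ exists. Let $H_s$ say that $W_s$ is a model. For $y\neq s$, define recursively
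\[H_y=R_y\wedge\Diamond_{y^{(1)}}\Theta_{y^{\leftarrow}},\qquad\Theta_y=\exists W_y\,(H_y\wedge\Theta_{y^{\downarrow}}),\]
where $\Theta$ of a missing point is $0=0$. Finally, let $S_y=\bigwedge_{z\leq_1y}H_z$.
\end{definition}

The formula $H_y$ is arithmetical, and the free variables of $\Theta_y$ are among the $W_z$ with $z<_1y$. The formula $S_x$ implies the standing assumptions for $W_x$. Apart from these, it consists of statements decided by $W_x$. Hence
\begin{equation}\label{eq:inside}
\vdash S_x\wedge\Diamond_x\phi\to\Diamond_x(S_x\wedge\phi).
\end{equation}

\begin{lemma}\label{lem:export}
Let $t\leq_1a<_1b$. Let $\psi$ be decided by $W_a$, with free variables among the $W_z$ for $z\leq_1a$. If $\vdash S_b\to\psi$ then $\vdash S_a\wedge\Theta_{a^{\downarrow}}\to\psi$.
\end{lemma}
\begin{proof}
Call $y>_1a$ \emph{good} if $\vdash S_{y^{(1)}}\wedge\Theta_y\to\psi$. No $W_y$ with $y>_1a$ is free in $\psi$. So $b$ is good, and $y>_1a$ is good whenever $y^{\downarrow}$ is.

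Suppose $y^{\leftarrow}$ is good, and let $x=y^{(1)}$. From $S_x\wedge\Theta_y$ we get $\Diamond_x(S_x\wedge\Theta_{y^{\leftarrow}})$ by \eqref{eq:inside}, and then $\Diamond_x\psi$ by ($\Diamond$1). Either $x=a$ or $W_a\in W_x$, so $\psi$ is decided by $W_x$, and ($\Diamond$2) gives $\psi$. Thus $y$ is good. Since $b$ is reached from $a^{\downarrow}$ by the operations $\leftarrow$ and $\downarrow$, the point $a^{\downarrow}$ is good.
\end{proof}

We write $\Theta_a^{<b}$ for the formula $\Theta_a$ computed in the forest of points below $b$.

\begin{lemma}\label{lem:truncate}
If $t\leq_1a<_1b$ then $\vdash S_a\wedge\Theta_{a^{\downarrow}}\to\Diamond_{a^{(1)}}\Theta_a^{<b}$.
\end{lemma}
\begin{proof}
Let $p=b^{(1)}$. By \eqref{eq:inside}, $S_b$ implies $\Diamond_p(S_p\wedge\Theta_{b^{\leftarrow}})$. In the forest of points below $b$, the path from $a$ to $p$ goes through last children, and the last child of $p$ is $b^{\leftarrow}$. The formulas $H_y$ along this path are unchanged. So $S_p\wedge\Theta_{b^{\leftarrow}}$ implies $\Theta_a^{<b}$. By ($\Diamond$1) and ($\Diamond$3), $S_b$ implies $\Diamond_{a^{(1)}}\Theta_a^{<b}$. This statement is decided by $W_a$, so Lemma \ref{lem:export} applies.
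\end{proof}

We write $\Theta^P$ for the formula $\Theta_t$ of the forest $P$. Its only free variable is $W_s$.

\begin{lemma}\label{lem:step}
If $Q$ is a reduct of a forest $P$ then $\vdash H_s\wedge\Theta^P\to\Diamond_s\Theta^Q$. A proof can be found primitive recursively from the steps leading to $Q$, verifiably in $\ACA$.
\end{lemma}
\begin{proof}
Removal of the last point $b$ is covered by Lemma \ref{lem:truncate} with $a=t$. So it suffices to show $\vdash H_s\wedge\Theta_t\to\Theta'_t$, where primes refer to the result of one reflection at $(a,b,j)$.

By Lemma \ref{lem:forest}, the only old point $y$ for which some $y^{(i)}$ can change is $a$. In particular, $\Theta'_{a^{\downarrow}}$ is $\Theta_{a^{\downarrow}}$. Let $x$ be the old parent of $a$. Let $a^*=a$ if $j=0$, and $a^*=\tilde a$ otherwise. We first show
\begin{equation}\label{eq:local}
\vdash S_x\wedge\Theta_a\to\Theta'_{a^*}.
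\end{equation}

If $j=0$, then $\tilde a$ is a new sibling just before $a$, and $\Theta'_{\tilde a}$ is $\Theta_a^{<b}$ up to the names of bound variables. So \eqref{eq:local} follows from Lemma \ref{lem:truncate}.

Suppose $j\geq 1$. Let $Y=\{y\mid a\leq_1y<_1b\}$ and $p=b^{(1)}$. Note that $b^{(i)}\in Y$ for $1\leq i\leq j$. Let $\chi$ be the $\Sigma^1_j$ formula
\[\exists(W_y)_{y\in Y}\Bigl[\bigwedge_{y\in Y}H_y\ \wedge\ \Diamond_p\Theta_{b^{\leftarrow}}\ \wedge\bigwedge_{1\leq i\leq j}W_{b^{(i)}}\text{ is a }\beta_{i-1}\text{-model}\Bigr],\]
with each bound $W_y$ renamed to $W_{\tilde y}$. Its free variables are among the $W_z$ with $z<_1a$. The formula $S_b$ implies $W_b\vDash\chi$. By (F2) and transitivity it also implies $W_a\prec_jW_b$, and hence $W_a\vDash\chi$. By Lemma \ref{lem:export}, $S_a\wedge\Theta_{a^{\downarrow}}$ implies $W_a\vDash\chi$.

In the new forest, $\tilde a$ takes the place of $a$ among the children of $x$. The path of last children from $\tilde a$ runs through the $\tilde y$ with $y\in Y$ and then reaches $a$. The sibling preceding $a$ is the copy of $b^{\leftarrow}$. The new $a^{(i)}$ is the copy of $b^{(i)}$ when $i\leq j$, and is unchanged when $i>j$. Arithmetical formulas are absolute for $W_a$. So the witnesses to $\chi$ in $W_a$, followed by $W_a$ itself, witness $\Theta'_{\tilde a}$. This proves \eqref{eq:local}.

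The formula $\Theta'_t$ comes from $\Theta_t$ by replacing $\Theta_a$ with $\Theta'_{a^*}$. Follow the path of $\leftarrow$ and $\downarrow$ steps from $t$ to $a$ backwards. Starting from \eqref{eq:local}, we obtain $\vdash S_{y^{(1)}}\wedge\Theta_y\to\Theta'_y$ at each further point $y$ of the path. A $\downarrow$ step uses only logic, and a $\leftarrow$ step uses \eqref{eq:inside} and ($\Diamond$1). The case $y=t$ is the claim. All these proofs were built by explicit recursions on the finite forest, which gives the last assertion.
\end{proof}

\begin{theorem}\label{thm:wf}
For each $k\geq 1$ and each $m$, $\CA{k}$ proves that $C_{k+1,m}$ is well-founded.
\end{theorem}
\begin{proof}
Strong $\Sigma^1_k\text{-}\mathrm{DC}_0$ proves that every set belongs to a countable coded $\beta_k$-model. It is equivalent to $\CA{k}$ for $k\leq 2$, and $\Pi^1_4$-conservative over it for $k\geq3$ \cite[\S\S VII.6--VII.7]{Simpson}. So we may argue in this theory.

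Suppose $g$ codes an infinite annotated sequence of reducts $P_0=C_{k+1,m},P_1,\ldots$. Choose $\beta_k$-models
\[g\in W_s\in W_t\in W_{c_0}\in\cdots\in W_{c_m}\in W^*.\]
Each is $\prec_k$ the later ones. Each $U(W_y)$ is consistent, because $W^*$ satisfies it. No point of $P_0$ has a sibling, so all the $H_y$ are true, and $W^*\vDash\Theta^{P_0}$.

Put $U=U(W_s)$. Let $\sigma$ be the sentence ``there is an $i$ such that $U+\Theta^{P_i}$ is consistent'', with $W_s$ named by $\mathbf{W}$ and $g$ by its index. We have just shown that $\sigma$ is true.

By Lemma \ref{lem:step}, $U+\Theta^{P_i}$ proves the consistency of $U+\Theta^{P_{i+1}}$. Since $U$ can read $P_{i+1}$ off $g$, the theory $U+\Theta^{P_i}$ proves $\sigma$. Therefore $\sigma$ implies that $U+\sigma$ is consistent. This argument uses only $\ACA$ and the fact that $g$ is a sequence of reducts. That fact is decided by $W_s$, so the argument can also be carried out in $U$. Thus $U+\sigma$ is consistent and proves its own consistency. This contradicts the second incompleteness theorem relativized to the oracle $W_s$.
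\end{proof}

\subsection{Ordinal Bounds}

\begin{theorem}\label{thm:ca}
For every $k\geq 1$, $|\CA{k}|=\sup_mo(C_{k+1,m})$. Hence $|\mathrm{Z}_2|=\sup_{n,m}o(C_{n+2,m})$.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:wf}, each $o(C_{k+1,m})$ exists and is less than $|\CA{k}|$. Conversely, suppose $\CA{k}\vdash\WF(\lhd)$. By Theorems \ref{thm:towers} and \ref{thm:embed}, for each $r$ there is an $m$ with $|r|<o(C_{k+1,m})$.
\end{proof}

We now put this in the form used in \cite{T-half}. Recall that $\mu$-arithmetic extends Peano arithmetic by arbitrarily nested least fixed points $\mu xX.\phi$, with closure and induction rules. We use the theorem that it proves the same $\Pi^1_1$ statements as $\CA{2}$, where these are written with a free predicate (\cite{Mollerfeld}; see also \cite[\S2.3]{T-half}).

Call a closed formula \emph{positive} if it is in negation normal form and has no subformula $t\notin\mu xX.\phi$. A \emph{cut-free deduction} is a well-founded proof built from true literals by the rules for $\wedge$, $\vee$, and $\exists$, the $\omega$ rule, repetition, and the closure rule. The last of these infers $t\in\mu xX.\phi$ from $\phi(t,\mu xX.\phi)$.

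\begin{theorem}\label{thm:mu}
If $\mu$-arithmetic proves a sequent $\Gamma$ of positive formulas, then $\Gamma$ has a cut-free deduction of height less than $o(C_{3,m})$ for some $m$. No ordinal less than $\sup_mo(C_{3,m})$ bounds the heights needed for all such $\Gamma$.
\end{theorem}
\begin{proof}
Build a primitive recursive proof tree for $\Gamma$ by applying the rules backwards in a fair order, closing a branch when a true literal appears. The formulas along an infinite branch form a set $Z\supseteq\Gamma$ with no true literal. Whenever $Z$ contains the conclusion of a rule, it contains one of the premises.

We claim that every formula in $Z$ is false. For a closed $\mu$-expression $\nu$, let $\nu^Z$ be the set of $i$ such that the formula $i\in\nu$ is not in $Z$. We show, by induction on the finitely many subformulas $\psi(\vec x,\vec X)$ of $\Gamma$, that if $\psi(\vec n,\vec\nu)\in Z$ then $\psi(\vec n,\vec\nu^{\,Z})$ is false. Only the case $t\in\mu yY.\phi$ is not immediate. Let $\nu$ be the closed instance of $\mu yY.\phi$ in question. By the closure rule and the inductive hypothesis, $\nu^Z$ is closed under the operator defined by $\phi(y,Y,\vec n,\vec\nu^{\,Z})$. So it contains the least fixed point, as required.

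This argument takes place in $\mu$-arithmetic with a free predicate for the branch. Since that theory proves $\Gamma$, it proves that the tree is well-founded. Then so does $\CA{2}$, and Theorem \ref{thm:ca} bounds the height.

For optimality, let $\lhd$ be the child relation in the reduction tree of $C_{3,m}$, and let $r$ be its root. Put $\nu=\mu xX.\forall y\,(\neg\,y\lhd x\vee Xy)$. By Theorem \ref{thm:wf}, $\mu$-arithmetic proves the positive formula $r\in\nu$. Consider any cut-free deduction of it. By induction on $\alpha$, each subdeduction of height $\alpha$ has a true conclusion when $\nu$ is read as $\{x\mid|x|<\alpha\}$. So the deduction has height greater than $|r|=o(C_{3,m})$.
\end{proof}

\section{ZFC}

\subsection{Embedding}

Fix a tower of order $\omega$ with $E(c_0,c_1,c_2,c_j)$ for all $j\geq 3$. By Lemma \ref{lem:elementary}, each $M_{c_j}$ is an elementary substructure of $M$. Lemma \ref{lem:separation} now applies to all formulas.

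\begin{lemma}\label{lem:indiscernible}
The elements $c_1$ and $c_2$ satisfy the same formulas in $M$ with parameters from $M_{c_0}$.
\end{lemma}
\begin{proof}
Suppose $M\vDash\psi(\vec p,c_2)$, where $\psi$ is $\Sigma_k$ and $\vec p\ll c_0$. Then $\psi^\dagger(\vec p,c_2,c_3,\vec u)$ is true for $\vec u=c_4,\ldots,c_{\ell+4}$. Apply Shift with $c=c_{\ell+5}$ and $c_3<_{k+1}c$. We obtain $b'<_{k+1}c$ and $\vec u\,'$ with $\psi^\dagger(\vec p,c_1,b',\vec u\,')$. So $M_{b'}\vDash\psi(\vec p,c_1)$, and $M\vDash\psi(\vec p,c_1)$ by Lemma \ref{lem:elementary}. For the converse, apply this to $\neg\psi$.
\end{proof}

The relation $\in$ on $M$ need not be extensional or well-founded. We repair this in the standard way; compare \cite{Friedman}. Let $\mathrm{ZF}^-$ be ZF without power set, formulated with collection.

\begin{lemma}\label{lem:zfminus}
The structure $M$ interprets, without parameters, a model $V^*$ of $\mathrm{ZF}^-$ whose natural numbers are definably isomorphic to those of $M$.
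\end{lemma}
\begin{proof}
We work in $M$. Every definable subclass of a stage $M_{c_j}$ consists of the members of some element, and we use this without comment. Collection holds because each stage is elementary and contains the members of its elements.

Call $x$ \emph{ungrounded} if it belongs to some $y$ such that every member of $y$ has a member in $y$. In that case some member of $x$ is ungrounded. Conversely, if a member of $x$ is ungrounded, then adjoining $x$ to its witness shows that $x$ is ungrounded. So $x$ is grounded exactly when all its members are. Also, $\in$-induction holds on the grounded elements for every formula. Otherwise the grounded counterexamples in a large enough stage would witness that they are themselves ungrounded.

Let $x\sim y$ if $\langle x,y\rangle$ belongs to a set of pairs which is a bisimulation for $\in$. This is an equivalence relation, and its restriction to any stage is such a set. Hence $x\sim y$ exactly when every member of either is equivalent to a member of the other.

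Let $V^*$ consist of the grounded elements modulo $\sim$, where $x$ belongs to $y$ if $x$ is equivalent to a member of $y$. We have just shown extensionality and foundation. Any definable class of grounded elements of a stage forms a grounded element. This gives pairing, union, and separation, and with collection in $M$ it gives collection in $V^*$.

By induction on the numbers and $\in$-induction, the usual recursion defines an isomorphism from the numbers of $M$ onto the finite ordinals of $V^*$. By induction it respects the primitive recursive functions. Its range is a set by collection, so infinity holds.
\end{proof}

\begin{theorem}\label{thm:zfc-embed}
If there is a tower of order $\omega$ with $E(c_0,c_1,c_2,c_j)$ for all $j\geq 3$, then $\ZFC\nvdash\WF(\lhd)$.
\end{theorem}
\begin{proof}
Let $L^*$ be the constructible universe of $V^*$. It satisfies $\mathrm{ZF}^-+V=L$, and hence choice. By condensation, it satisfies power set provided that it has no largest cardinal.

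Suppose $\delta$ is its largest cardinal. Since $\delta$ is definable in $M$, it has a representative in $M_{c_0}$. So does every smaller ordinal, since $M_{c_0}$ contains the members of its elements.

For $c\in\{c_1,c_2\}$, let $\gamma(c)$ be the least ordinal of $V^*$ with no representative $\ll c$. This exists because the ordinals with such a representative form a set in $V^*$. Since $c_1\in M_{c_2}\prec M$, the ordinal $\gamma(c_1)$ has a representative in $M_{c_2}$. Therefore $\gamma(c_1)\neq\gamma(c_2)$.

Let $R(c)\in L^*$ be the $<_L$-least reflexive well-ordering of a subset of $\delta$ with order type $\gamma(c)$. The statement $(\xi,\eta)\in R(c)$ is a formula of $M$ about $c$ and representatives of $\xi,\eta<\delta$. By Lemma \ref{lem:indiscernible}, $R(c_1)=R(c_2)$. So $\gamma(c_1)=\gamma(c_2)$, a contradiction. Thus $L^*\vDash\ZFC$.

If $L^*$ satisfied $\WF(\lhd)$, it would contain a rank function for $\lhd$. The numbers in $G$ form a non-empty set in $V^*$, and one of least rank would contradict Desc.
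\end{proof}

\subsection{Well-Foundedness}

Here we can use the intended meaning of the relations. The treatment of reflection is that of \cite{Hunter}.

\begin{definition}
A \emph{realization} of a pattern is a map $\rho$ from its points to admissible ordinals above $\omega$ such that:
\begin{itemize}
\item if $x<y$ then $\rho(x)<\rho(y)$,
\item if $x<_iy$ with $i\geq 1$ then $L_{\rho(x)}\prec_{\Sigma_i}L_{\rho(y)}$,
\item if $E(d,a,b,c)$ then $\rho(a)$ and $\rho(b)$ satisfy the same formulas in $L_{\rho(c)}$ with ordinal parameters below $\rho(d)$.
\end{itemize}
\end{definition}

\begin{lemma}[$\ZFC$]\label{lem:realize}
A pattern which has a realization is well-founded.
\end{lemma}
\begin{proof}
The map $\xi\mapsto L_\xi$ and the satisfaction relation for sets are uniformly $\Delta_1$ over admissible $L_\beta$ with $\beta>\omega$. So being a realization of a given pattern is $\Delta_1$ and absolute. Using the $\Sigma_i$ truth predicate, $L_\xi\prec_{\Sigma_i}L_\beta$ is expressed over $L_\beta$ by a $\Pi_i$ formula $\mathrm{St}_i(\xi)$ which does not depend on $\beta$.

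We show that a realization $\rho$ extends along any copying step without raising its maximum value.

For reflection at $(a,b,j)$, consider the following statement: there is a realization $\rho'$ of $\{x\mid x<b\}$ which agrees with $\rho$ below $a$, such that $\mathrm{St}_i(\rho'(x))$ holds whenever $x<_ib$ and $1\leq i\leq j$. This is $\Sigma_{j+1}$ with parameters in $L_{\rho(a)}$. It is true in $L_{\rho(b)}$, as $\rho$ shows, so it is true in $L_{\rho(a)}$. Take a witness $\rho'$ there and put $\rho(f(x))=\rho'(x)$.

For a shift at $(d,a,b,c)$, consider the following statement about $\xi$: there is a realization $\rho'$ of $\{x\mid x<c\}$ which agrees with $\rho$ below $d$, such that $\rho'(b)=\xi$ and $\mathrm{St}_i(\rho'(x))$ holds whenever $x<_ic$ and $i\geq 1$. Its parameters are below $\rho(d)$. In $L_{\rho(c)}$ it is true of $\rho(b)$, so it is true of $\rho(a)$. Again take a witness and put $\rho(f(x))=\rho'(x)$.

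In both cases all the added relations are realized, and so are their transitive closures. Removing the maximal points then lowers the maximum value, or leaves the empty pattern. Along an infinite sequence of reducts, the least possible maximum value of a realization would therefore decrease forever.
\end{proof}

\begin{lemma}\label{lem:seed}
For each $n\geq 3$, $\ZFC$ proves that $D_n$ has a realization.
\end{lemma}
\begin{proof}
By the reflection theorem, the uncountable cardinals $\kappa$ with $L_\kappa\prec_{\Sigma_n}L$ form a proper class $K$. Choose $\gamma_0\in K$. Then choose a set $X\subseteq K$ of $(2^{\gamma_0})^+$ cardinals above $\gamma_0$, and then $\gamma_3<\cdots<\gamma_n$ in $K$ above $X$. There are at most $2^{\gamma_0}$ sequences of types over $\gamma_0$ in $L_{\gamma_3},\ldots,L_{\gamma_n}$. So some $\gamma_1<\gamma_2$ in $X$ have the same sequence. Put $\rho(c_i)=\gamma_i$.
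\end{proof}

\subsection{Ordinal Bounds}

\begin{theorem}
For each $n\geq 3$, $\ZFC$ proves that $D_n$ is well-founded. All the $D_n$ are well-founded if and only if $\ZFC$ is $\Pi^1_1$-sound, and in that case
\[|\ZFC|=\sup_no(D_n).\]
Moreover, every sequent of positive $\mu$-formulas provable in $\ZFC$ then has a cut-free deduction of height less than some $o(D_n)$, and this bound is optimal.
\end{theorem}
\begin{proof}
The first claim follows from Lemmas \ref{lem:realize} and \ref{lem:seed}. So if $\ZFC$ is $\Pi^1_1$-sound, each $D_n$ is well-founded and $o(D_n)<|\ZFC|$.

Conversely, suppose that every $D_n$ is well-founded and that $\ZFC\vdash\WF(\lhd)$. By Theorems \ref{thm:towers} and \ref{thm:zfc-embed}, for each $r$ there is an $n$ with $|r|<o(D_n)$. In particular $|r|\neq\infty$, so $\lhd$ is well-founded. Every $\Pi^1_1$ sentence is provably equivalent to one of the form $\WF(\lhd)$. Hence $\ZFC$ is $\Pi^1_1$-sound, and $|\ZFC|\leq\sup_no(D_n)$.

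The last claim follows by the proof of Theorem \ref{thm:mu}, with $\ZFC$ in place of both $\mu$-arithmetic and $\CA{2}$, and $D_n$ in place of $C_{3,m}$.
\end{proof}

\end{document}
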